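\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Anomalous dissipation under vanishing forces]
{Anomalous dissipation under vanishing forces for the inhomogeneous and homogeneous Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the 3-D incompressible Navier-Stokes equations can dissipate a fixed amount of energy in the inviscid limit, from fixed initial data, while the external force tends to zero in $L^p$ for every finite $p$. For a stratified fluid at rest, with density bounded from above and below, we find the sharp condition on the modulus of continuity of the density under which this happens. For constant density it happens for steady Euler flows that lie in $C^\beta$ for all $\beta<1$, whereas it is impossible for Lipschitz ones. In both cases the limiting dissipation is Lipschitz and strictly increasing in time. In the examples of Bru\`e and De Lellis \cite{BD}, by contrast, the force drives the cascade and does not vanish in the limit.
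\end{abstract}
\maketitle

\section{Introduction}

We study the limit $\nu\to0$ in the three-dimensional incompressible inhomogeneous Navier-Stokes system
\begin{equation}\label{INS}
\left\{
\begin{array}{l}
\p_t\rho+u\cdot\na\rho=0,\qquad (t,x)\in(0,T)\times\Omega,\\
\rho(\p_tu+u\cdot\na u)-\nu\Delta u+\na P=-g\rho e_3+f,\\
\dive u=0,\\
(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{array}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the pressure $P$. With $\T=\R/2\pi\Z$, we work either in the slab $\Omega=\T^2\times(-1,1)$ with gravity $g>0$ and $u=0$ on $\p\Omega$, or on $\Omega=\T^3$ with $\rho\equiv1$ and $g=0$. The second case is the classical Navier-Stokes system.

At fixed viscosity, merely bounded densities are now well understood. Lions \cite{Lions} constructed global weak solutions. Paicu, Zhang and Zhang \cite{PZZ}, using the Lagrangian method of Danchin and Mucha \cite{DM1}, obtained unique global solutions for densities bounded from above and below, with a smallness condition on the velocity in 3-D. Vacuum was allowed in \cite{DM2}, and Hao, Shao, Wei and Zhang \cite{HSWZ} reached the critical spaces $L^2(\R^2)$ and $\dot H^{1/2}(\R^3)$; see also \cite{Sk,Vi}. The estimates behind these results degenerate as $\nu\to0$.

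For smooth data and in the absence of boundaries, solutions converge to the Euler solution as long as the latter is smooth, see \cite{Da}. For rough data, such as a heavy fluid lying on a light one, the expected behavior is the zeroth law of turbulence: the dissipation
\[
\cD^\nu(t)=\nu\int_0^t\|\na u^\nu(t')\|_{L^2(\Omega)}^2\,dt'
\]
should stay away from zero. We know of no proof of this for fixed data and $f=0$.

With a force, the first example is due to Bru\`e and De Lellis \cite{BD}. It was developed further in \cite{BCCDS,Ch}, and dissipation spread in time was obtained in four dimensions in \cite{JS}. In these works a prescribed mixing flow advects one component of the velocity, as in the passive scalar constructions \cite{DEIJ,CCS}. The force is what sustains the mixing flow, so it does not tend to zero. On the inviscid side, convex integration gives Euler solutions that mix across a vortex sheet \cite{Sz} or a Rayleigh-Taylor interface \cite{GKS}, and Euler solutions that dissipate passive scalars \cite{BSW}. These are not known to be limits of viscous flows.

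Here we allow only forces that disappear together with the viscosity:
\begin{equation}\label{van}
\lim_{\nu\to0}\|f^\nu\|_{L^p((0,T)\times\Omega)}=0\qquad\text{for every }p<\infty .
\end{equation}
In particular $f^\nu\to0$ in $L^1(0,T;L^2)$, which is the class of perturbations admitted in Kato's formulation of the inviscid limit \cite{Kato}. Such forces do no work in the limit, and they cannot disturb a Lipschitz solution of the Euler equations on $\T^3$. To our knowledge, the following theorems give the first examples of anomalous dissipation under \eqref{van} with fixed initial data.

We start with a stratified fluid at rest in the slab:
\begin{equation}\label{data}
u_0=0,\qquad \rho_0=\rho_0(x_3)\ \text{Borel},\qquad 0<c_0\le\rho_0\le C_0 .
\end{equation}
A \emph{weak solution} is a distributional solution with $c_0\le\rho\le C_0$ and $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1_0)$ such that, for a.e. $t$,
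\begin{equation}\label{energy}
\frac12\int_\Omega\rho|u|^2(t)\,dx+\cD^\nu(t)\le\int_0^t\!\!\int_\Omega(f\cdot u-g\rho u_3)\,dx\,dt'.
\end{equation}
Such solutions exist by \cite{Lions}. A solution is \emph{regular} if $u\in C^\infty([0,T]\times\overline\Omega)$ and $f\in L^\infty$.

\begin{thm}\label{thm1}
{\sl Let $T>0$ and assume \eqref{data}. Let $\omega$ be positive, nondecreasing and concave on $(0,\infty)$, and set
\[
\mathcal I(\omega)=\int_0^1\frac{dr}{\sqrt{r\,\omega(r)}} .
\]

{\rm(i)} Suppose that $\mathcal I(\omega)=\infty$ and $\rho_0(y)-\rho_0(y')\le\omega(y-y')$ for all $y'<y$. Then every family of weak solutions with $f^\nu\to0$ in $L^1(0,T;L^2)$ satisfies $u^\nu\to0$ in $L^\infty(0,T;L^2)$ and $\cD^\nu(T)\to0$.

{\rm(ii)} Suppose that $\mathcal I(\omega)<\infty$ and that, for some $y_*>0$, one has $\rho_0(y)-\rho_0(y')\ge\omega(y-y')$ whenever $-y_*<y'<0<y<y_*$. Then there are regular solutions $(\rho^\nu,u^\nu)_{\nu>0}$ of \eqref{INS} whose forces satisfy \eqref{van}, and a strictly increasing Lipschitz function $\cD$, such that
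\[
\lim_{\nu\to0}\cD^\nu(t)=\cD(t)\qquad\text{for all }t\in[0,T].
\]}
\end{thm}

For the Rayleigh-Taylor problem the limit is explicit.

\begin{thm}\label{thm2}
{\sl Let $u_0=0$, and let $\rho_0=\rho_\pm$ for $\pm x_3>0$, where $\rho_+>\rho_->0$. Let $0<\lambda\le\frac12$, set
\[
a(t)=\lambda\,\frac{\rho_+-\rho_-}{\rho_++\rho_-}\,g t^2,
\]
and assume $a(T)<\frac12$. There are regular solutions of \eqref{INS} whose forces satisfy \eqref{van}, such that
\[
\lim_{\nu\to0}\cD^\nu(t)=\frac{2\pi^2}3(1-2\lambda)\,g(\rho_+-\rho_-)\,a(t)^2\qquad\text{for all }t\in[0,T].
\]
Moreover $\rho^\nu$ converges weakly-$*$ to the profile that equals $\rho_\pm$ for $\pm x_3\ge a(t)$ and is affine in between.}
\end{thm}

Neither gravity nor a variable density is needed. Let $(r,\theta,x_3)$ be cylindrical coordinates on $\{r<\pi\}\subset\T^3$. A \emph{columnar vortex} is a field $U_\theta(r)e_\theta$ with compact support in $\{r<\pi\}$. It is a steady solution of the Euler equations.

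\begin{thm}\label{thm3}
{\sl Let $\Omega=\T^3$, $\rho\equiv1$ and $g=0$. Let $U\ne0$ be a smooth columnar vortex, and let $T>0$, $q>2$, $p_0\in[1,\infty)$ and $\e_0>0$. There is a continuous columnar vortex $u_0$, smooth away from one cylinder $\{r=r_*\}$, with
\[
|\na u_0|\le C\bigl(1+\bigl|\log|r-r_*|\bigr|\bigr)^q,\qquad \|u_0-U\|_{W^{1,p_0}}\le\e_0,
\]
for which the following holds. There are solutions
\[
u^\nu\in C([0,T]\times\T^3)\cap C^\infty((0,T]\times\T^3),\qquad\nu>0,
\]
of \eqref{INS} with datum $u_0$, whose forces are smooth for $t>0$ and satisfy \eqref{van}, and a strictly increasing Lipschitz function $\cD$, such that $\cD^\nu(t)\to\cD(t)$ for all $t\in[0,T]$.}
\end{thm}

\begin{rmk}
For $\rho_0=\bar\rho+\mathrm{sgn}(x_3)\,\omega(|x_3|)$ with $\bar\rho>\omega(1)$, the upper bound in Theorem \ref{thm1} holds with $2\omega$ and the lower bound with $\omega$. So anomalous dissipation under \eqref{van} is possible if and only if $\mathcal I(\omega)<\infty$. If $\omega(r)=r|\log r|^q$ near $0$, this means $q>2$. The oscillation of the density may be as small as one wishes.
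\end{rmk}

\begin{rmk}
The datum in Theorem \ref{thm3} lies in $C^\beta$ for all $\beta<1$, and this is optimal in the H\"older scale. Indeed, if $u_0$ is a Lipschitz steady Euler flow, the classical relative energy inequality gives
\[
\|u^\nu-u_0\|_{L^\infty(0,T;L^2)}^2+\cD^\nu(T)\le C\bigl(\nu+\|f^\nu\|^2_{L^1(0,T;L^2)}\bigr).
\]
Since the solutions in Theorem \ref{thm3} are bounded, each is the only Leray-Hopf solution with its datum and force.
\end{rmk}

\begin{rmk}
We do not settle the problem with $f^\nu\equiv0$. For our data some perturbation is necessary, because the unforced solution keeps the symmetry of the datum and has no anomaly. Our forces depend on $\nu$ and are small in Lebesgue norms only, while those of \cite{BD} are bounded in H\"older norms. Our velocities converge weakly but not strongly.
\end{rmk}

The proofs rest on two observations. First, a singular datum can split, by its own dynamics, into two streams that pass through each other with a suitable mutual friction. We place the streams in alternating layers of thickness $\ell\sim\sqrt\nu$. Second, motions transverse to the relative velocity of the streams cost a force of size $O(\ell)$ only. We use them to corrugate the layers, so that the molecular viscosity produces the friction required.

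Several ingredients come from elsewhere. Interpenetrating streams and their realization by thin layers go back to DiPerna and Majda \cite{DiM} and Brenier \cite{Br}. Two-fluid descriptions of Rayleigh-Taylor mixing with drag \cite{Yo} and entraining plumes \cite{MTT} are classical physical models. The enhancement of diffusion by corrugated level sets is Nakamura's effective diffusivity \cite{Na}; for a rigorous use of eddy diffusivities see \cite{AV}.

Section \ref{s2} contains the layer construction. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{s3}, and Theorem \ref{thm3} in Section \ref{s4}. In all three constructions it suffices to show that $\cD^\nu\to\cD$ in $L^1(0,T)$. As $\cD^\nu$ is monotone and $\cD$ is continuous, this gives convergence at every $t<T$, and we may enlarge $T$ slightly at the outset.

\section{Layered flows and eddy viscosity}\label{s2}

\subsection{Cell flows}
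Fix a bounded open interval $I$, an exponent $p\in[2,\infty)$ and a Borel function $\rho_0:I\to[c_0,C_0]$. The slow variables are $(t,s)\in Q=[0,T]\times I$. The fast variables are $(\xi,\zeta)\in\bS^2$, where $\bS=\R/2\Z$ carries the normalized measure. We write $\langle\cdot\rangle$ for the mean over $\bS^2$, $\langle\cdot\rangle_\xi$ for the mean in $\xi$, and $\|\cdot\|_p$ for the norm of $L^p(Q\times\bS^2)$. Subscripts $t,s,\zeta$ denote derivatives. A function is \emph{localized} if it is smooth and vanishes for $(t,s)$ outside a compact subset of $(0,T]\times I$.

A \emph{cell flow} is a localized field $(V,c)$, $c=(c_1,c_2)$, with
\[
\p_sV+\p_\xi c_1+\p_\zeta c_2=0 .
\]
Its material derivative is $D=\p_t+V\p_s+c_1\p_\xi+c_2\p_\zeta$. In an expression such as $DV$, the derivative is always that of the flow to which $V$ belongs. The \emph{foot} $\eta(t,s,\xi,\zeta)\in I$ is the $s$-coordinate at time $0$ of the trajectory through the given point, and the \emph{density} of the flow is $\rho_0\circ\eta$. Each $\eta(t,\cdot)$ pushes the measure of $I\times\bS^2$ forward to that of $I$. Approximating $\rho_0$ in $L^p(I)$ by continuous functions, we see that for feet $\eta_j$ of cell flows,
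\begin{equation}\label{foot}
\eta_j\to\eta\ \text{ in measure}\quad\Longrightarrow\quad\|\rho_0\circ\eta_j-\rho_0\circ\eta\|_p\to0 .
\end{equation}

A \emph{layered flow} is a localized function $v(t,s,\zeta)$ that is even and has mean zero in $\zeta$. We identify it with the cell flow $V=v$, $c=(0,w)$, where $w=-\int_0^\zeta v_s\,d\zeta'$. It is \emph{monotone} if $v_\zeta\le0$ for $0\le\zeta\le1$.

A \emph{friction} is a function $F\in L^p(Q\times\bS)$, even in $\zeta$, whose primitive $\Sigma=\int_0^\zeta F\,d\zeta'$ is nonpositive for $0\le\zeta\le1$ and vanishes at $\zeta=1$.

\subsection{Realization of a friction}
We first represent a friction by a variable viscosity $h^2$.

\begin{lem}\label{lem1}
{\sl Let $v$ be a monotone layered flow with density $\rho$, let $F$ be a friction, and let $\e>0$. There are a layered flow $\tilde v$ with density $\tilde\rho$ and a localized function $h(t,s,\zeta)$ such that
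\[
\|\tilde v-v\|_\infty+\|D\tilde v-Dv\|_\infty+\|\tilde\rho-\rho\|_p+\|\p_\zeta(h^2\tilde v_\zeta)-F\|_p\le\e .
\]
The first three terms can be made arbitrarily small while $\p_\zeta(h^2\tilde v_\zeta)$ and the support of $\tilde v-v$ stay fixed.}
\end{lem}

\begin{proof}
The function $-\Sigma\ge0$ belongs to $L^p(Q;W^{1,p}_0(0,1))$. By shrinking its support and mollifying, we approximate it there by a smooth $\Sigma_1\ge0$ with compact support in $(0,T)\times I\times(0,1)$. Let $\varphi_1$ be a cut-off in this open set with $\varphi_1=1$ on $\operatorname{supp}\Sigma_1$, and let $b=\varphi_1\sqrt{\Sigma_1+\e_1}$, extended evenly in $\zeta$. For suitable $\Sigma_1$ and small $\e_1$ we have $\|\p_\zeta(b^2)+F\|_p\le\e/2$.

Take a localized $\varphi(t,s)\ge0$ equal to $1$ on $\operatorname{supp}b$, and set $\tilde v=v+\e_2\varphi\cos\pi\zeta$. Then $\tilde v_\zeta<0$ on $\operatorname{supp}b\cap\{0<\zeta<1\}$. Hence $h=b/\sqrt{|\tilde v_\zeta|}$ is localized, and $h^2\tilde v_\zeta=-b^2$ for $0\le\zeta\le1$. Here and above, $\p_\zeta(b^2)$ is compared with $F$ on $0\le\zeta\le1$; this suffices because $\p_\zeta(h^2\tilde v_\zeta)$ and $F$ are both even. It remains to let $\e_2\to0$ and to use \eqref{foot}.
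\end{proof}

The next proposition replaces the variable viscosity by a constant one. The fluid is sent rapidly through a corrugation, which increases the area of the layers without mixing them.

\begin{prop}\label{prop1}
{\sl Let $v$ be a layered flow with density $\rho$, let $h(t,s,\zeta)$ be localized, and let $\cL=\beta\,\p_\xi^2+\p_\zeta^2$ with $\beta(t,s)>0$ smooth. For every $\e>0$ there are a number $\kappa>0$, a cell flow $(V,c)$ with density $\varrho$, and a measure preserving diffeomorphism $\cG$ of $Q\times\bS^2$ that fixes $t$ and $s$, such that
\begin{gather*}
\|V\circ\cG-v\|_\infty+\|\varrho\circ\cG-\rho\|_p\le\e,\\
\bigl\|(\varrho DV-\kappa\cL V)\circ\cG-\bigl(\rho Dv-\p_\zeta(h^2v_\zeta)\bigr)\bigr\|_p\le\e .
\end{gather*}
The $(t,s)$-support of $V$ lies in the union of those of $v$ and $h$. On every open time interval where $h\equiv0$, the flow $(V,c)$ is independent of $\xi$.}
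\end{prop}

\begin{proof}
Choose $\kappa$ with $\kappa\|v_{\zeta\zeta}\|_p\le\e/4$, and set $k=h\sqrt{2/(\kappa\beta)}$. For $n\in\pi\mathbb N$, let $G=(G_1,G_2)$ be the time-one map on $\bS^2$ of the divergence free field
\[
\bigl(-n^{-2}k_\zeta\sin n\xi,\ n^{-1}k\cos n\xi\bigr),
\]
in which $(t,s)$ is a parameter. Put $\cG(t,s,\cdot)=(t,s,G(\cdot))$. In the variables $(n\xi,\zeta)$ this field is $n^{-1}$ times a fixed smooth field. Therefore
\[
\p_\xi G_1=1+O(n^{-1}),\qquad\p_\xi G_2=-k\sin n\xi+O(n^{-1}),
\]
and these expansions may be differentiated in $\zeta$. Since $G$ preserves area,
\[
\cL_Gz:=\bigl(\cL(z\circ G^{-1})\bigr)\circ G=\dive_{\xi,\zeta}(M\na_{\xi,\zeta}z),\qquad
M=(\na G)^{-1}\begin{pmatrix}\beta&0\\0&1\end{pmatrix}(\na G)^{-T}.
\]
The second row of $(\na G)^{-1}$ is $(-\p_\xi G_2,\p_\xi G_1)$, so $M_{22}=\beta(\p_\xi G_2)^2+(\p_\xi G_1)^2$. As $v$ does not depend on $\xi$,
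\[
\kappa\langle\cL_Gv\rangle_\xi=\kappa\,\p_\zeta\bigl(\langle M_{22}\rangle_\xi v_\zeta\bigr)=\p_\zeta\bigl((\kappa+h^2)v_\zeta\bigr)+O(n^{-1}).
\]
We fix $n$ so large that
\begin{equation}\label{eff}
\|\kappa\langle\cL_Gv\rangle_\xi-\p_\zeta(h^2v_\zeta)\|_p\le\e/2 .
\end{equation}

The oscillating part $Z=\kappa(\cL_Gv-\langle\cL_Gv\rangle_\xi)$ is localized, and we balance it by inertia. Choose a smooth $\hat\rho(t,s,\zeta)\ge c_0$ with $\|(\rho/\hat\rho-1)Z\|_p\le\e/4$. Let $\Pi$ be the solution of $\p_\xi^2\Pi=Z/\hat\rho$ with $\langle\Pi\rangle_\xi=0$, and let $\varphi(t,s)$ be localized and equal to $1$ on $\operatorname{supp}h$. For large $N$ define the cell flow
\[
v^N=v+N^{-1}\p_\xi\Pi,\qquad c^N=\bigl(N\varphi-N^{-1}\Pi_s,\ w\bigr).
\]
Then $Dv^N=Dv+Z/\hat\rho+O(N^{-1})$. Along its trajectories $\dot s=v+O(N^{-1})$ and $\dot\zeta=w$, and neither $v$ nor $w$ depends on $\xi$. By Gronwall's inequality the feet converge uniformly to that of $v$, so the densities $\rho^N$ converge to $\rho$ in $L^p$ by \eqref{foot}. Consequently, in $L^p$,
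\[
\rho^NDv^N-\kappa\cL_Gv^N\longrightarrow\rho Dv-\kappa\langle\cL_Gv\rangle_\xi+(\rho/\hat\rho-1)Z .
\]

Finally, push the divergence free field $\p_t+v^N\p_s+c^N\cdot\na_{\xi,\zeta}$ forward by $\cG$. The result has the form $\p_t+V\p_s+c\cdot\na_{\xi,\zeta}$, and $(V,c)$ is a cell flow. It satisfies $V\circ\cG=v^N$, $(DV)\circ\cG=Dv^N$ and $\varrho\circ\cG=\rho^N$. With \eqref{eff}, this proves both estimates for large $N$. The last two assertions hold because $G$ is the identity and $\Pi=0$ outside the $(t,s)$-support of $h$.
\end{proof}

\subsection{Layered flows made of two streams}
Let $0<\delta<\frac12$. Let $\alpha,d$ be smooth functions on a relatively open subset of $Q$, with $0<\alpha<1/(1+\delta)$ and $0\le d\le d_0$. They describe two streams with volume fractions $\alpha$ and $1-\alpha$. We set
\begin{equation}\label{two}
v_1=(1-\alpha)d,\quad v_2=-\alpha d,\quad D_i=\p_t+v_i\p_s,\quad m=\alpha_t+(\alpha v_1)_s .
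\end{equation}
Thus $m$ is the rate at which the first stream gains volume from the second.

Let $H$ be smooth, even and nonincreasing on $\R_+$, with $H=1$ on $[0,1-\delta]$, $H=0$ on $[1+\delta,\infty)$, $\int_0^\infty H=1$ and $|H'|\le2/\delta$. Define
\begin{equation}\label{prof}
v=d\,\bigl(H(\zeta/\alpha)-\alpha\bigr),\qquad|\zeta|\le1 .
\end{equation}
This function is even, has mean zero, and is nonincreasing on $[0,1]$. We define $w$ and $D$ as for layered flows. The set $\bigl||\zeta|-\alpha\bigr|\le\delta\alpha$ is called the \emph{transition layer}.

\begin{lem}\label{lem2}
{\sl Suppose that $|d_t|+|d_s|+(|\alpha_t|+d|\alpha_s|)/\alpha\le W(t,s)$. Outside the transition layer, $(v,Dv)$ equals $(v_1,D_1v_1)$ for $|\zeta|<\alpha$ and $(v_2,D_2v_2)$ for $|\zeta|>\alpha$. If $m\equiv0$, these two regions are invariant under the flow. Moreover
\begin{align}
|Dv+mv_\zeta|&\le CW&&\text{in the transition layer, for }\zeta>0,\label{lay1}\\
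|Dv|&\le C\delta^{-1}W\bigl(\mathbf 1_{|\zeta|\le2\alpha}+\alpha\bigr)&&\text{everywhere},\label{lay2}
\end{align}
where $C$ depends only on $d_0$.}
\end{lem}

\begin{proof}
Let $0\le\zeta\le1$, $y=\zeta/\alpha$ and $\mathcal H(y)=\int_0^yH$. Then $w=-\p_s\bigl(\alpha d(\mathcal H(y)-\zeta)\bigr)$, and differentiation gives
\begin{align*}
\alpha Dy&=-(\alpha d)_s\bigl(\mathcal H(y)-\alpha y\bigr)-y\alpha_t+y\alpha d\,\alpha_s,\\
Dv&=(d_t+vd_s)\bigl(H(y)-\alpha\bigr)-d(\alpha_t+v\alpha_s)+dH'(y)Dy,\\
m&=\alpha_t+(1-\alpha)(\alpha d)_s-\alpha d\,\alpha_s .
\end{align*}
In the transition layer $|y-1|\le\delta$ and $|\mathcal H(y)-1|\le\delta$, so $|\alpha Dy+m|\le C\delta\alpha W$. Since $v_\zeta=dH'(y)/\alpha$, this proves \eqref{lay1}. The bounds $|m|+|D_2v_2|\le C\alpha W$ and $|D_1v_1|\le CW$ then give \eqref{lay2}. If $m\equiv0$, then $D(\zeta/\alpha)=0$ below the layer and $D\bigl((1-\zeta)/(1-\alpha)\bigr)=0$ above it, which proves the invariance.
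\end{proof}

\section{Stratified fluids with bounded density}\label{s3}

\subsection{The stable case}

\begin{proof}[Proof of Theorem \ref{thm1} {\rm(i)}]
We omit the index $\nu$. By \cite{DL}, a divergence free field $u\in L^2(0,T;H^1_0)$ has a measure preserving flow $X$, and the bounded solution of the transport equation satisfies $\rho(t,X(t,y))=\rho_0(y_3)$. Let $\Phi$ be a primitive of $\rho_0$ and let $\delta=X_3(t,y)-y_3$. Since $\int\Phi(X_3)\,dy=\int\Phi(y_3)\,dy$,
\[
-\int_0^t\!\!\int_\Omega\rho u_3\,dx\,dt'=\int_\Omega\bigl(\Phi(X_3)-\Phi(y_3)-\rho_0(y_3)\delta\bigr)dy\le\int_\Omega|\delta|\,\omega(|\delta|)\,dy .
\]
Put $\e=\nu+\|f\|_{L^1(0,T;L^2)}$, which we may assume is at most $1$, and $z(t)=\e+\int_0^t\|u\|_{L^2}$. Then $\|\delta\|_{L^2}\le z$. Concavity gives $\omega(r)\le\omega(z)(1+r/z)$, so the last integral is at most $Cz\,\omega(z)$. It also gives $\e^2\le C\e\,\omega(\e)\le Cz\,\omega(z)$. Hence \eqref{energy} and Young's inequality yield
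\[
\|u\|_{L^\infty(0,t;L^2)}^2+\cD^\nu(t)\le Cz(t)\,\omega(z(t)).
\]
Thus $z'\le C\sqrt{z\,\omega(z)}$, that is, $\int_\e^{z(T)}(r\omega(r))^{-1/2}dr\le CT$. As $\e\to0$ and $\mathcal I(\omega)=\infty$, we get $z(T)\to0$, and the result follows.
\end{proof}

\subsection{Mixing zones}
From now on in this section $s=x_3$ and $I=(-1,1)$. Let $a\in C^{1,1}([0,T])$ be nondecreasing, with
\begin{equation}\label{front}
a(0)=0,\qquad0<a<\tfrac12\ \text{ on }(0,T],\qquad a'^2\le Ca .
\end{equation}
In the zone $|s|<a(t)$ we define
\[
\alpha=\frac12\Bigl(1-\frac sa\Bigr),\quad v_1=(1-\alpha)a',\quad v_2=-\alpha a',\quad\eta_1=-a\alpha^2,\quad\eta_2=a(1-\alpha)^2 .
\]
Below the zone we put $\alpha=1$, $v_1=0$, $\eta_1=s$, and above it $\alpha=0$, $v_2=0$, $\eta_2=s$. Write $\alpha_1=\alpha$ and $\alpha_2=1-\alpha$. Where $\alpha_i>0$ we have $\p_s\eta_i=\alpha_i$ and $D_i\eta_i=0$. So $\eta_i$ is the initial height of a particle of the $i$-th stream, and its density is $\rho_i=\rho_0(\eta_i)$. In the zone,
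\begin{equation}\label{acc}
D_1v_1=(1-\alpha)a''+\alpha\frac{a'^2}{2a},\qquad D_2v_2=-\alpha a''-(1-\alpha)\frac{a'^2}{2a}.
\end{equation}
The excess of buoyancy over inertia is
\[
K=\rho_2(g+D_2v_2)-\rho_1(g+D_1v_1)\quad\text{for }|s|<a,\qquad K=0\quad\text{otherwise}.
\]

\begin{prop}\label{prop2}
{\sl Assume \eqref{data}, \eqref{front} and $K\ge0$ a.e. There are regular solutions of \eqref{INS} whose forces satisfy \eqref{van}, such that $\rho^\nu\to\alpha_1\rho_1+\alpha_2\rho_2$ weakly-$*$, and $\cD^\nu$ converges in $L^1(0,T)$ to
\begin{equation}\label{Dform}
\cD(t)=4\pi^2\int_0^t\!\!\int_I\alpha(1-\alpha)Ka'\,ds\,dt' .
\end{equation}}
\end{prop}

\begin{proof}
\emph{Step 1. The friction.} For a pair $z_1,z_2$ of functions of $(t,s)$, let $[z_i]$ equal $z_1$ for $|\zeta|<\alpha$ and $z_2$ for $\alpha<|\zeta|\le1$. Define $P(t,s)$ by $P_s=-\sum_i\alpha_i\rho_i(g+D_iv_i)$, and set $F_1=-(1-\alpha)K$, $F_2=\alpha K$. Then
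\begin{equation}\label{bal}
[\rho_i]\bigl(g+[D_iv_i]\bigr)+P_s=[F_i],
\end{equation}
and $[F_i]$ is a friction because $K\ge0$.

\emph{Step 2. Smoothing.} We claim that there are monotone layered flows for which $(\rho,v,Dv)$ is arbitrarily close to $([\rho_i],[v_i],[D_iv_i])$ in $L^p$. The point is to keep the accelerations bounded at the edges of the zone.

Let $\Psi(\sigma)$ equal $\sigma$ for $\sigma\le-1$, $-(1-\sigma)^2/4$ for $|\sigma|\le1$, and $0$ for $\sigma\ge1$. Then $\eta_1=a\Psi(s/a)$. Fix a smooth even function $\Theta$ such that $\Theta=\sigma^2-1$ on $[0,1]$, $\Theta=\sigma$ on $[2,\infty)$, and $\Theta/\sigma$ is nondecreasing on $(0,\infty)$. Note that $\Theta'>0$ on $(0,\infty)$. With an even mollifier $j_\e\ge0$ supported in $[-\e,\e]$, and with $a$ extended by $0$ for $t<0$, set
\[
\Psi_\e=\Psi*j_{\e^2}+\e\Theta,\qquad a_\e=\e+a(\cdot-2\e)*j_\e,\qquad\sigma=s/a_\e .
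\]
The function $a_\e$ is constant near $t=0$, and $a_\e''$ and $a_\e'^2/a_\e$ are bounded uniformly in $\e$. For small $\e$ we have $2a_\e<1$, and
\[
\Psi_\e(\sigma)-\Psi_\e(-\sigma)=\sigma,\qquad0<\Psi_\e'<1,\qquad\sigma\Psi_\e'-\Psi_\e\ge0 .
\]
The last inequality holds for $\Theta$ by construction. It holds for $\Psi*j_{\e^2}$ because this function is concave and the expression vanishes for $|\sigma|\ge2$. Define
\[
\eta_1^\e=a_\e\Psi_\e(\sigma),\quad\eta_2^\e=s-\eta_1^\e,\quad\alpha^\e=\Psi_\e'(\sigma),\quad v_i^\e=-\p_t\eta_i^\e/\p_s\eta_i^\e .
\]
These are two streams as in \eqref{two}, with $m=0$, and $d=v_1^\e-v_2^\e\ge0$ is localized. With $Y=\Psi_\e/\Psi_\e'$,
\[
v_1^\e=a_\e'(\sigma-Y),\qquad D_1v_1^\e=a_\e''(\sigma-Y)-\frac{a_\e'^2}{a_\e}\,Y\,\frac{\Psi_\e\Psi_\e''}{\Psi_\e'^2}.
\]
Both vanish for $|\sigma|\ge2$. Both are bounded uniformly in $\e$, since $\Psi_\e''$ is bounded and
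\begin{itemize}
\item on $[-2,0]$ we have $\Psi_\e'\ge\frac14$;
\item on $[0,1+\e^2]$ we have $\Psi_\e'\ge C^{-1}((1-\sigma)_++\e)$ and $|\Psi_\e|\le C((1-\sigma)_++\e)^2$;
\item on $[1+\e^2,2]$ we have $\Psi_\e=\e\Theta$, so the quotients do not depend on $\e$.
\end{itemize}
The second stream is the mirror image of the first. As $\e\to0$, we have $\alpha^\e\to\alpha$, and $(\eta_i^\e,v_i^\e,D_iv_i^\e)\to(\eta_i,v_i,D_iv_i)$ in measure on $\{\alpha_i>0\}$. At $t=0$, $\eta_1^\e$ is increasing in $s$ and equals $(1-\e)s$ for $s\le-2\e$. So at a point where $\alpha_i>0$, the initial height of the $i$-th stream is $\eta_i^\e/(1-\e)$ for small $\e$, and it converges to $\eta_i$.

Now define $v$ by \eqref{prof}, with $\alpha^\e$ in place of $\alpha$. For fixed $\e$ the function $W$ of Lemma \ref{lem2} is bounded, so $Dv$ is bounded uniformly in $\delta$ by \eqref{lay1}. Letting first $\delta\to0$ and then $\e\to0$, we obtain the claim from Lemma \ref{lem2}, \eqref{foot} and dominated convergence.

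\emph{Step 3. Scaling.} Let $\e>0$ be given. We combine \eqref{bal}, Step 2, Lemma \ref{lem1} and Proposition \ref{prop1} with $\beta=1$. Since $P_s\circ\cG=P_s$, we obtain $\kappa>0$ and a cell flow such that
\begin{equation}\label{close}
\|\varrho(g+DV)+P_s-\kappa\cL V\|_p+\|\varrho\circ\cG-[\rho_i]\|_p+\|V\circ\cG-[v_i]\|_p\le\e .
\end{equation}
For small $\nu$ put
\begin{equation}\label{ell}
\ell=\pi\big/\bigl\lfloor\pi\sqrt{\kappa/\nu}\bigr\rfloor,\qquad\text{so that}\qquad\nu/\ell^2=\kappa+O(\ell).
\end{equation}
Set $\rho^\nu=\varrho$ and $u^\nu=(\ell c_1,\ell c_2,V)$, evaluated at $(t,x_3,x_1/\ell,x_2/\ell)$. The field $u^\nu$ is smooth and divergence free on $\Omega$, and it vanishes near $t=0$ and near $\p\Omega$. The operator $\p_t+u^\nu\cdot\na$ acts as $D$, so $\rho^\nu$ solves the transport equation with datum $\rho_0$. We define $f^\nu$ by the momentum equation with pressure $P$. Then
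\[
f^\nu=\bigl(\varrho(g+DV)+P_s-\kappa\cL V\bigr)e_3+O(\ell)\qquad\text{in }L^\infty .
\]
Horizontal averages over $\T^2$ coincide with averages over $\bS^2$. Hence $\|f^\nu\|_{L^p}\le4\pi^2\e$ and $\ell\le\e$ for all $\nu$ below some threshold. We apply this with $p=j$ and $\e=1/j$, and let $j=j(\nu)\to\infty$ slowly enough. This gives \eqref{van}. The weak-$*$ convergence of $\rho^\nu$ follows from \eqref{close}, because $\rho^\nu$ is $2\ell$-periodic horizontally.

\emph{Step 4. The dissipation.} For regular solutions,
\[
\cD^\nu(t)=E^\nu(0)-E^\nu(t)+\int_0^t\!\!\int_\Omega f^\nu\cdot u^\nu,\qquad E^\nu=\int_\Omega\rho^\nu\bigl(\tfrac12|u^\nu|^2+gx_3\bigr)dx .
\]
We may take $\nu$ so small in Step 3 that $\ell|c|\le\e$. By \eqref{close}, $u^\nu$ is then bounded in $L^2((0,T)\times\Omega)$, so the work of $f^\nu$ tends to zero. Also $E^\nu$ converges in $L^1(0,T)$ to
\[
E=4\pi^2\sum_i\int_I\alpha_i\rho_i\bigl(\tfrac12v_i^2+gs\bigr)ds,
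\]
and $E^\nu(0)=E(0)$. Take $\eta_i$ as the variable of integration. Its range does not depend on $t$, and each particle path is $C^{1,1}$ in time. Using \eqref{bal} and $\sum_i\alpha_iv_i=0$, we find
\[
E'=4\pi^2\sum_i\int_I\alpha_iF_iv_i\,ds=-4\pi^2\int_I\alpha(1-\alpha)Ka'\,ds .
\]
This proves \eqref{Dform}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} {\rm(ii)}]
Let $\omega_1(r)=\int_0^r\omega$, so that $r\omega(r)/2\le\omega_1(r)\le r\omega(r)$. Since $\mathcal I(\omega)<\infty$, for $b>0$ we can define $a$ by
\[
t=\int_0^{a(t)}\frac{dr}{\sqrt{2b\,\omega_1(r)}} .
\]
Then $a''=b\,\omega(a)$ and $a'^2/(2a)\le b\,\omega(a)$. Choose $b\le g/(8C_0)$ so small that $a(T)<\min(y_*,\frac12)$. In the zone, $-a<\eta_1<0<\eta_2<a$ and $\eta_2-\eta_1\ge a/2$. Hence $\rho_2-\rho_1\ge\omega(a)/2$, and by \eqref{acc},
\[
K\ge\bigl(g/2-2bC_0\bigr)\omega(a)\ge g\,\omega(a)/4>0 .
\]
Proposition \ref{prop2} applies, and \eqref{Dform} is Lipschitz and strictly increasing.
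\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Here $a''=a'^2/(2a)$, so \eqref{acc} gives $K=(1-2\lambda)g(\rho_+-\rho_-)\ge0$ in the zone. Since $\int_I\alpha(1-\alpha)\,ds=a/3$, the result follows from Proposition \ref{prop2}.
\end{proof}

\section{The case of constant density}\label{s4}

The centrifugal force now takes the place of gravity. Two new difficulties arise. Friction also acts on the angular momentum, which drives the motion. In addition, the direction of the relative velocity turns with respect to the fluid, so a corrugation can stay aligned with it only for a short time. Throughout this section all densities equal $1$.

\subsection{An entraining stream}
After a reflection, we may choose $r_*\in(0,\pi)$ with $\Omega_*=U_\theta(r_*)/r_*>0$. Let $s=(r^2-r_*^2)/2$, so that $dx=ds\,d\theta\,dx_3$, and let $I=(0,s_*)$ with $s_*$ small. To leading order the velocity will be
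\[
\frac vr\,e_r+\frac{\gamma+\mu v}r\,e_\theta,
\]
where $v$ is a layered flow and $\gamma,\mu$ depend on $(t,s)$. Let $\cN$ stand for $Dv$ minus the friction. As we check in Section \ref{s43}, the radial and azimuthal components of the force, multiplied by $r$, are then
\begin{equation}\label{res}
\begin{split}
\cR_1&=\cN-r^{-2}\bigl(v^2+(\gamma+\mu v)^2\bigr)+r^2P_s,\\
\cR_2&=\mu\cN+\gamma_t+v\gamma_s+v\mu_t+v^2\mu_s .
\end{split}
\end{equation}
We first make both vanish for a flow with two streams.

Let $L=\log(1/s)$ and $L_*=\log(1/s_*)$. Define
\[
\mu=L^{q/2},\qquad B=\mu_s+r^{-2}\mu(1+\mu^2),\qquad S_0=\Omega_*s\mu/10,
\]
and let $\gamma_0(s)$ solve the linear equation
\begin{equation}\label{g0}
\gamma_0'+2r^{-2}\mu^2\gamma_0=-BS_0\quad\text{on }(0,2s_*),\qquad\gamma_0(0)=r_*^2\Omega_* .
\end{equation}
The coefficients are $O(L^q)$, hence integrable, and $|\gamma_0'|\le CL^q$. With a smooth cut-off $\varphi$ equal to $1$ on $[0,1]$ and supported in $(-1,2)$, we set
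\[
u_0=U+\mathbf 1_{s>0}\,\varphi(s/s_*)\bigl(r^{-1}\gamma_0e_\theta-U\bigr).
\]
Then $|\na(u_0-U)|\le CL^q\mathbf 1_{0<s<2s_*}$ with $C$ independent of $s_*$. So $u_0$ satisfies the bounds of Theorem \ref{thm3} if $s_*$ is small.

The motion reaches the position $s$ at the time $t_f(s)=2T(L_*/L)^{q/2-1}$. Since $q>2$, this time tends to $0$ with $s$. Put $b=t-t_f(s)$ and $\mathcal O=\{(t,s)\in Q:b>0\}$, and define
\begin{equation}\label{defs}
\begin{gathered}
R=s^{10}e^{-1/b}\,\mathbf 1_{\mathcal O},\qquad\gamma=\gamma_0-\int_0^t(\mu R)_s\,dt',\qquad S=-\frac{\gamma_s+2r^{-2}\mu^2\gamma}B,\\
v_{1,2}=\tfrac12\bigl(S\pm\sqrt{S^2+4R}\bigr),\qquad r^2P_s=r^{-2}\bigl(\gamma^2+(1+\mu^2)R\bigr)-R_s .
\end{gathered}
\end{equation}
Outside $\mathcal O$, and in particular near $s=s_*$, we have $R=0$ and $\gamma=\gamma_0$. We extend $P$ to a Lipschitz function on $\T^3$ by requiring $\na P=-u_0\cdot\na u_0$ for $s\notin I$.

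On $\mathcal O$ we have two streams as in \eqref{two}, with $d=v_1-v_2$ and $\alpha=-v_2/d$. They satisfy
\begin{equation}\label{mom}
v_1+v_2=S,\qquad-v_1v_2=R=\alpha v_1^2+(1-\alpha)v_2^2 .
\end{equation}
For arbitrary $v$ and $\cN$, substitution of \eqref{defs} into \eqref{res} gives
\begin{equation}\label{alg}
\cR_2-\mu\cR_1=B(v^2-Sv-R)=B(v-v_1)(v-v_2).
\end{equation}
So for the two streams it suffices to solve $\cR_1=0$. This requires the frictions
\[
F_i=D_iv_i-r^{-2}\bigl(v_i^2+(\gamma+\mu v_i)^2\bigr)+r^2P_s,
\]
and the next lemma shows that they have the right sign.

\begin{lem}\label{lem3}
{\sl If $s_*$ is small enough, the following holds on $\mathcal O$.

{\rm(a)} $F_i=-k_iv_i$ with $k_i\ge\Omega_*\mu/2$, and $\alpha F_1+(1-\alpha)F_2=-md$.

{\rm(b)} We have $\alpha\le s^8e^{-1/b}$. For $W=C\mu(1+b^{-2})$,
\[
|d_t|+|d_s|+\frac{|\alpha_t|+d|\alpha_s|}\alpha+\frac{|R_t|+d|R_s|}R+k_1+k_2\le W .
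\]
In particular $\int_{\mathcal O}\alpha W^p\,ds\,dt<\infty$ for all $p<\infty$.

{\rm(c)} The function
\begin{equation}\label{DNS}
\cD(t)=2\pi^2\int_Ir^{-2}\bigl(\gamma_0^2-\gamma^2-(1+\mu^2)R\bigr)\,ds
\end{equation}
is Lipschitz and strictly increasing on $[0,T]$.}
\end{lem}

\begin{proof}
In the proof of (a), all constants are independent of $s_*$, and $o(1)$ refers to $s_*\to0$. We have $|t_f^{(k)}|\le C_ks^{-k}$, hence $|\p_t^j\p_s^kR|\le C_{jk}s^{10-k}$. Also $B\le-1/s$ and $|B_s|\le C\mu/s^2$. By \eqref{g0},
\[
S-S_0=-B^{-1}(\p_s+2r^{-2}\mu^2)(\gamma-\gamma_0).
\]
It follows that $v_1\ge S\ge S_0/2\ge s$. As $v_2=-R/v_1$ and $v_1=S-v_2$, we conclude that
\begin{equation}\label{small}
S-S_0,\quad v_1-S_0,\quad v_2\quad\text{and their first derivatives are }O(s^6).
\end{equation}

Let $\Lambda=r^{-2}\bigl(2\gamma\mu+(1+\mu^2)S\bigr)$ and $D_S=\p_t+S\p_s$. Since $v_i^2-R=Sv_i$,
\begin{equation}\label{Fi}
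F_i=D_iv_i-R_s-\Lambda v_i .
\end{equation}
Inserting $R=-v_1v_2$, we obtain $F_i=-k_iv_i$ with
\[
k_1=\Lambda-D_S\log v_1-\p_sv_2,\qquad k_2=\Lambda-D_S\log R+D_S\log v_1-\p_sv_1 .
\]
Here $\Lambda=(2\Omega_*+o(1))\mu$. By \eqref{small}, both $D_S\log v_1$ and $\p_sv_1$ equal $S_0'+o(1)$, and $0\le S_0'\le\Omega_*\mu/10$. Furthermore
\[
S_0t_f'=\tfrac15\Omega_*T(q/2-1)L_*^{q/2-1}\ge2
\]
for small $s_*$. Thus $D_Sb\le0$, and $D_S\log R\le10S/s=\Omega_*\mu+o(1)$. This proves the lower bounds on $k_i$.

From \eqref{mom} and $\alpha v_1+(1-\alpha)v_2=0$ we get
\[
R_s=\alpha D_1v_1+(1-\alpha)D_2v_2+md .
\]
Together with \eqref{Fi}, this gives the identity in (a). We now fix $s_*$. Part (b) follows from \eqref{small}, the formula $\alpha=R/(v_1d)$ and the definition of $R$.

For (c), let $\psi=r^{-2}(1+\mu^2)$. From $\gamma_s=-BS-2r^{-2}\mu^2\gamma$ and $\p_s(r^2)=2$ one finds
\[
-\mu\,\p_s(r^{-2}\gamma)=\psi\Lambda+\tfrac12S\psi_s .
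\]
We differentiate \eqref{DNS} and integrate by parts, with no boundary terms:
\begin{align*}
\cD'&=2\pi^2\int_I\bigl(-2\mu R\,\p_s(r^{-2}\gamma)-\psi R_t\bigr)ds\\
&=2\pi^2\int_I\psi\bigl(2\Lambda R-(SR)_s-R_t\bigr)ds=2\pi^2\int_{\{b>0\}}\psi R\,(k_1+k_2)\,ds .
\end{align*}
This is bounded. It is positive for every $t>0$, because $t_f(s)\to0$ as $s\to0$.
\end{proof}

\subsection{Approximation by layered flows}

\begin{lem}\label{lem4}
{\sl Let $p\in[2,\infty)$ and $\e>0$. There are a layered flow $v$, a localized $h(t,s,\zeta)$, smooth functions $\hat\gamma,\hat\mu,\chi$ on $Q$, and a finite union $J$ of closed time intervals with the following properties.

{\rm(a)} $\hat\gamma-\gamma_0$ is localized, and $\|\hat\gamma-\gamma\|_\infty+\|\hat\mu-\mu\|_p+\|\langle v^2\rangle-R\|_p\le\e$.

{\rm(b)} The residuals \eqref{res}, formed with $\hat\gamma$, $\hat\mu$, the pressure $P$ and $\cN=Dv-\p_\zeta(h^2v_\zeta)$, satisfy $\|\cR_1\|_p+\|\cR_2\|_p\le\e$.

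{\rm(c)} $h=0$ for $t\notin J$, and for $t$ in a neighborhood of $J$,
\begin{equation}\label{frob}
\chi_t=r^{-2}\hat\gamma,\qquad\chi_s=r^{-2}\hat\mu .
\end{equation}}
\end{lem}

\begin{proof}
Since $\mu\in L^{2p}(I)$, an error in $\cN$ that is small in $L^{2p}$ changes both residuals by a small amount in $L^p$.

\emph{Step 1. The transition layer.} On $\mathcal O$ define $v$ by \eqref{prof}. With $H=H(\zeta/\alpha)$, set
\[
\Sigma=F_1\zeta H-F_2(1-\zeta)(1-H),\qquad0\le\zeta\le1 .
\]
Let $F$ be the even extension of $\Sigma_\zeta$, and put $v=F=0$ outside $\mathcal O$. By Lemma \ref{lem3} (a), $\Sigma\le0$, and
\[
F=F_1H+F_2(1-H)-mv_\zeta+(F_1-F_2)(\zeta-\alpha)\,\p_\zeta H\qquad\text{for }0\le\zeta\le1 .
\]
Hence $|F|\le C\delta^{-1}W(\mathbf 1_{|\zeta|\le2\alpha}+\alpha)$, and by Lemma \ref{lem3} (b), $F$ is a friction for every finite exponent.

Take $\cN=Dv-F$. By Lemma \ref{lem2}, the definition of $F_i$ and \eqref{alg}, both residuals vanish outside the transition layer. Inside it, $|\cN|\le CW$ by \eqref{lay1}, and $|B|d^2\le C$. So $|\cR_1|+|\cR_2|\le CW^2$ there, and
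\[
\|\cR_1\|_p^p+\|\cR_2\|_p^p\le C\delta\int_{\mathcal O}\alpha W^{2p}\,ds\,dt .
\]
Also $\langle v^2\rangle\to R$ uniformly as $\delta\to0$, by \eqref{mom}. We fix $\delta$ small.

\emph{Step 2. Localization.} Let $\varphi_0$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Replace $d$ in \eqref{prof} by $\varphi_0(R/\e_1)d$, and replace $\gamma$ by
\[
\hat\gamma=\gamma_0+\varphi_0(s/\e_1)(\gamma-\gamma_0).
\]
The set $\{R\ge\e_1\}$ is compact in $\mathcal O$, so we obtain a monotone layered flow. The function $\hat\gamma-\gamma_0$ is localized, and $\hat\gamma-\gamma\to0$ in $C^1$ as $\e_1\to0$.

By Lemma \ref{lem3} (b), the hypothesis of Lemma \ref{lem2} holds with $CW$ in place of $W$, uniformly in $\e_1$. The terms $v\gamma_s$ and $v^2\mu_s$ are bounded. By \eqref{lay2} and dominated convergence, the residuals therefore converge in $L^p$ to those of Step 1. We fix $\e_1$ small and apply Lemma \ref{lem1} with exponent $2p$. This gives $v$ and $h$ that satisfy (a) and (b) with $\hat\mu=\mu$, and with $\e/2$ in place of $\e$.

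\emph{Step 3. Concentration of the friction in time.} Let $0<\varsigma<\frac16$, and let $\tau$ be small with $T/\tau\in\mathbb N$. Let $j$ be smooth and $1$-periodic, supported in $\Z+[-\varsigma,\varsigma]$, with $\int_0^1j^2=1$. Let $j_1$ be a periodic primitive of $j^2-1$. With $\tilde F=\p_\zeta(h^2v_\zeta)$, define
\[
v^\tau=v+\tau j_1(t/\tau)\tilde F,\qquad h^\tau=j(t/\tau)h .
\]
Then $v^\tau$ is a layered flow. For fixed $\varsigma$,
\[
Dv^\tau=Dv+(j^2-1)\tilde F+O(\tau),\qquad\p_\zeta\bigl((h^\tau)^2v^\tau_\zeta\bigr)=j^2\tilde F+O(\tau).
\]
Thus $v$ and $\cN$ change by $O(\tau)$, on a fixed compact set. The function $h^\tau$ vanishes outside $J=[0,T]\cap\bigcup_k\{|t-k\tau|\le\varsigma\tau\}$.

Let $\varphi_k(t)$ equal $1$ for $|t-k\tau|\le2\varsigma\tau$ and $0$ for $|t-k\tau|\ge3\varsigma\tau$, with $|\varphi_k'|\le2/(\varsigma\tau)$. Put $A_k=\int_{k\tau}^tr^{-2}\hat\gamma\,dt'$ and
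\[
\chi=\int_0^sr^{-2}\mu\,ds'+\sum_{k=0}^{T/\tau}\varphi_kA_k,\qquad\hat\mu=r^2\chi_s .
\]
Then \eqref{frob} holds near $J$, and $|\hat\mu-\mu|\le C\tau L^q$. On the support of $v^\tau$ we have $\hat\mu_s-\mu_s=O(\tau)$. There $\hat\mu_t$ is bounded independently of $\varsigma$ and $\tau$, and it vanishes outside a set of times of measure $6\varsigma T$. Altogether, the residuals change in $L^p$ by at most $C\varsigma^{1/p}+C_\varsigma\tau$. We choose first $\varsigma$ and then $\tau$ small, and take $v^\tau$ and $h^\tau$ as $v$ and $h$.
\end{proof}

\subsection{The proof of Theorem \ref{thm3}}\label{s43}

\begin{proof}
Fix $p$ and $\e$, and take the functions given by Lemma \ref{lem4}. Apply Proposition \ref{prop1} with
\[
\beta=|\na(\theta-\chi)|^2=r^{-2}+r^2\chi_s^2 .
\]
The residuals \eqref{res} are pointwise functions of $(t,s,v,\cN)$, and their coefficients are bounded on the $(t,s)$-supports of $v$ and $h$. We thus obtain $\kappa>0$ and a cell flow $(V,c)$ for which the residuals formed with $V$, $\hat\gamma$, $\hat\mu$ and $\cN=DV-\kappa\cL V$ satisfy
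\begin{equation}\label{final}
\|\cR_1\|_p+\|\cR_2\|_p\le2\e,\qquad\|\langle V\rangle\|_p+\|\langle V^2\rangle-R\|_p\le2\e .
\end{equation}
Moreover, $(V,c)$ is independent of $\xi$ for $t\notin J$.

Define $\ell$ by \eqref{ell}, and evaluate $V$ and $c$ at $\xi=(\theta-\chi(t,s))/\ell$, $\zeta=x_3/\ell$. For $s\in I$ set
\[
u=\frac Vr\,e_r+\Bigl(\frac{\hat\gamma+\hat\mu V}r+\ell rc_1\Bigr)e_\theta+\ell c_2\,e_3 .
\]
This field equals $u_0$ at $t=0$ and for $s$ near $\p I$, and we extend it by $u_0$. In the volume preserving coordinates $(s,\theta,x_3)$ its components are $V$, $r^{-2}(\hat\gamma+\hat\mu V)+\ell c_1$ and $\ell c_2$. Hence, for any function $z(t,s,\xi,\zeta)$,
\begin{align*}
\dive u&=\ell^{-1}(r^{-2}\hat\mu-\chi_s)\,\p_\xi V,\\
(\p_t+u\cdot\na)z&=Dz+\ell^{-1}\bigl(r^{-2}\hat\gamma-\chi_t+(r^{-2}\hat\mu-\chi_s)V\bigr)\p_\xi z .
\end{align*}
At each time, either \eqref{frob} holds or $(V,c)$ is independent of $\xi$. So $\dive u=0$, and $\p_t+u\cdot\na$ acts as $D$ on $V$, on $c$ and on functions of $(t,s)$.

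Write $\dot z=(\p_t+u\cdot\na)z$. For any vector field,
\[
r\,e_r\cdot\dot u=(ru_r)^{\textstyle\cdot}-u_r^2-u_\theta^2,\qquad r\,e_\theta\cdot\dot u=(ru_\theta)^{\textstyle\cdot}.
\]
Since $\na(\theta-\chi)\perp e_3$, outside any fixed neighborhood of $\{s=0\}$ we have
\[
\nu\Delta u=\kappa(\cL V)\,r^{-1}(e_r+\hat\mu e_\theta)+O(\ell).
\]
Therefore, outside such a neighborhood,
\begin{equation}\label{force}
\p_tu+u\cdot\na u-\nu\Delta u+\na P=r^{-1}(\cR_1e_r+\cR_2e_\theta)+O(\ell),
\end{equation}
where $\cR_1=\cR_2=0$ for $s\notin I$.

Near $\{s=0\}$, where $u=u_0$ is not smooth, we use the heat flow. Let $\varphi(s)$ equal $1$ near $0$ and be supported in an interval on which $u=u_0$ at all times. Regard $u_0$ as a compactly supported field on $\R^2$, and put
\[
u^\nu=u+\varphi\,(e^{\nu t\Delta}u_0-u_0).
\]
On $\operatorname{supp}\varphi$ this field is azimuthal, with an amplitude that depends only on $(t,r)$. So $u^\nu$ is divergence free, continuous, smooth for $t>0$, and equal to $u_0$ at $t=0$. The expression $(\p_t-\nu\Delta)u^\nu$ vanishes near $s=0$. It is $O(\nu)$ on the rest of $\operatorname{supp}\varphi$, where $u_0$ is smooth. Also $u^\nu\cdot\na u^\nu=-r^{-1}|u^\nu|^2e_r$ converges uniformly to $u_0\cdot\na u_0$ on $\operatorname{supp}\varphi$.

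Hence $u^\nu$ satisfies \eqref{force} on all of $\T^3$, with an error that tends to zero uniformly as $\nu\to0$. Let $f^\nu$ be the Leray projection of $\p_tu^\nu+u^\nu\cdot\na u^\nu-\nu\Delta u^\nu$. It is smooth for $t>0$, and it is also the projection of the right-hand side of \eqref{force}. As in Section \ref{s3}, we take $p=j$ and $\e=1/j$, with $j=j(\nu)\to\infty$ slowly. Then that right-hand side tends to zero in every $L^p$, by \eqref{final}. The projection is bounded on $L^p$ for $1<p<\infty$, so \eqref{van} holds.

Finally, by \eqref{final} and Lemma \ref{lem4} (a), we have in $L^1(0,T)$
\[
\frac12\|u_0\|_{L^2}^2-\frac12\|u^\nu(t)\|_{L^2}^2=2\pi^2\int_Ir^{-2}\bigl(\gamma_0^2-\langle V^2+(\hat\gamma+\hat\mu V)^2\rangle\bigr)ds+o(1)\longrightarrow\cD(t),
\]
with $\cD$ given by \eqref{DNS}. In particular $u^\nu$ is bounded in $L^2((0,T)\times\T^3)$, so the work of $f^\nu$ tends to zero. The energy equality now gives $\cD^\nu\to\cD$ in $L^1(0,T)$, and Lemma \ref{lem3} (c) completes the proof.
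\end{proof}

\end{document}
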